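\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\MSp}{\mathbf{MSp}}
\newcommand{\MGL}{\mathbf{MGL}}
\newcommand{\MSL}{\mathbf{MSL}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{On the coefficient ring of symplectic algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the coefficient groups $\MSp_{p,q}(k)$ of symplectic algebraic cobordism in the half-plane $p<2q$, apart from a strip of width $O(\log^2p)$ along the line $p=2q$. Here $k$ is any field of characteristic not $2$, and its exponential characteristic is inverted. The groups vanish for $p-q$ odd. For $p-q$ even they embed in the $\eta$-periodic groups of Bachmann and Hopkins, and we have
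\[
\MSp_{p,q}(k)\cong\bigoplus_{a\ge0}I^a(k)^{\oplus n_a},
\]
where $I(k)$ is the fundamental ideal of the Witt ring and the $n_a$ come from an explicit generating function. The proof also gives a logarithmic vanishing curve in the Adams--Novikov spectral sequence of topological symplectic cobordism.
\end{abstract}

\maketitle

\section{The theorem of Bachmann and Hopkins without inverting $\eta$}

The main result of this paper determines the coefficients of symplectic algebraic cobordism on one side of the geometric diagonal, outside a thin strip.

Panin and Walter constructed the motivic ring spectrum $\MSp$ in \cite{PW2}. In \cite{PW3} they proved a Conner--Floyd theorem, which recovers hermitian $K$-theory from $\MSp$ by a change of coefficients. That paper obtains information on the coefficients themselves only in bidegree $(0,0)$. The topological ring $MSp_*$ is still unknown, despite extensive work by Kochman, Vershinin, Botvinnik and others \cite{Ko,Ve1,Ve2,Bo,AV}, so a complete answer is not to be expected.

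The main computation at the prime $2$ is due to Bachmann and Hopkins \cite{BH}. They invert the Hopf element $\eta\in\MSp_{1,1}(k)$ and find
\begin{equation}\label{E:BH}
\pi_{*,0}\,\MSp[\eta^{-1}]\cong W(k)[y_1,y_2,\dots],\qquad |y_i|=2i .
\end{equation}
Away from $2$ the diagonal $p=2q$ has been studied by Gigli \cite{Gi}. For $\MSL$, the slices and the stems $p-q\le3$ were computed by Nandy, R\"ondigs and Zolotarev \cite{NRZ}.

We invert neither $\eta$ nor $2$. Write $\MSp_{p,q}(k)=\MSp^{-p,-q}(\operatorname{Spec}k)$ and put
\[
m=p-q,\qquad c=2q-p .
\]
The groups vanish for $m<0$. Let $I\subset W=W(k)$ be the fundamental ideal, with $I^a=W$ for $a\le0$. For $s\ge1$ define integers $z(d,s)$ by
\begin{equation}\label{E:z}
\sum_{d\ge0}z(d,s)X^d=\prod_{\substack{j\ge1\\ j\ne2^i-1}}\frac1{1-X^j}\;
\sum_{n\ge0}\frac{X^{s(2^n-1)}}{(1+X^{3\cdot2^n-2})\,D_n(X)},
\end{equation}
where
\[
D_n(X)=(1-X^{2^{n+1}-1})\prod_{i\ge0,\ i\ne n}(1-X^{2^i-2^n})(1+X^{2^i+2^n-1}).
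\]
Everything is expanded in $\ZZ[[X]]$, so that $(1-X^{-a})^{-1}=-X^a(1-X^a)^{-1}$.

\begin{thm}\label{T:main}
Let $k$ be a field of exponential characteristic $e\ne2$. Suppose that $m\ge0$ and
\[
c\ \ge\ \bigl(\log_2(2m+16)\bigr)^2 .
\]
If $m$ is odd, then $\MSp_{p,q}(k)[1/e]=0$. If $m=2d$, then localization at $\eta$ maps $\MSp_{p,q}(k)[1/e]$ injectively to the degree $m$ part of $W[y_1,y_2,\dots]$. In a suitable $W$-basis the image is
\[
W^{\oplus z(d,c)}\ \oplus\ \bigoplus_{a\ge1}(I^a)^{\oplus\,(z(d,c+a)-z(d,c+a-1))}.
\]
The basis can be chosen over the prime field and independently of $c$.
\end{thm}

The term $n=0$ of \eqref{E:z} contributes the number $P(d)$ of partitions of $d$. The other terms together begin with $-X^{s+1}$. So within the range of the theorem, the $\eta$-periodic answer \eqref{E:BH} is the right one precisely when $c\ge m/2$. In the whole sector between that line and the strip the remaining terms are needed. The $n$th term comes from a periodicity with respect to a Ray class of bidegree $(2^{n+2}-3,\,2^{n+1}-1)$. This is the bidegree of the exotic periodicity operator $w_n$ of Andrews, Miller and Gheorghe \cite{Gh}.

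Since localization at $\eta$ is a ring homomorphism, the theorem has multiplicative consequences.

\begin{cor}\label{C:main}
Let $b\in\MSp_{p,q}(k)[1/e]$ with $p<2q$. Then $\MSp_{*,*}(k)[1/e,b^{-1}]$ is concentrated in even stems $m$ and embeds in $W[\eta^{\pm1},y_1,y_2,\dots][b^{-1}]$. In particular $b$ is nilpotent if and only if $\eta b$ is.
\end{cor}

Along the way we obtain a result on the classical ring.

\begin{thm}\label{T:top}
Consider the Adams--Novikov spectral sequence for $MSp_*$.
\begin{enumerate}
\item Its $E_4$-term vanishes in dimension $n$ and filtration $s\ge(\log_2(n+16))^2$.
\item For $n\ge2$, an element of $MSp_n$ of filtration greater than $3\log_2n$ is zero. In particular a product of more than $3\log_2n$ torsion classes of total dimension $n$ vanishes.
\end{enumerate}
\end{thm}

Theorem \ref{T:main} says nothing for $c\le0$ or inside the strip, and we have not determined the least possible width of the strip.

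The proof starts from a first order approximation to the Adams--Novikov $E_2$-term. This is a complex built on the $2\times2$ minors of a generic matrix with two rows. Its differential is a form of the first differentials found by Kochman \cite{Ko} and Vershinin \cite{Ve1}. The Ray classes we use are those of Vershinin's cobordism with singularities \cite{Ve2}. The new step is in \S\ref{S:koszul}. In the stem $m$ only about $\log_2m$ of these classes are present. Above a filtration quadratic in that number, one of them acts invertibly on each multigraded piece of the approximation. A relation of Bakuradze \cite{Ba} then forces $d_3$ to be exact. We pass to fields by the method of slices and the $\eta$-arithmetic square, following R\"ondigs, Spitzweck and {\O}stv{\ae}r \cite{RO,RSO1}.

\section{Preliminaries}\label{S:prelim}

Motivic spectra are written in bold, topological ones in italics. We grade the Adams--Novikov $E_2$-term by
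\[
M^{m,s}=\Ext^{s,\,2m+2s}_{MU_*MU}(MU_*,MU_*MSp).
\]
This group has dimension $2m+s$ and \emph{weight} $m+s$, and it vanishes unless $m,s\ge0$. The composite $MSp\to MU\to MSO$ is an equivalence away from $2$. Hence $M^{m,s}$ is a finite $2$-group for $s>0$, and it can be computed with $BP$ at the prime $2$. The first possible differential is the derivation
\[
d_3\colon M^{m,s}\to M^{m-2,s+3}.
\]
We write $Z^{m,s}$ for its kernel. For $r\ge3$ we consider the region
\[
\RR_r=\{(m,s): m\le2^{r+1}-3,\ s>r^2+r\}.
\]
It is stable under decreasing $m$ and increasing $s$. If $(m,c)$ satisfies the hypothesis of Theorem \ref{T:main} and $r=\lfloor\log_2(m+8)\rfloor$, then $c\ge(r+1)^2\ge r^2+r+4$. So we have
\begin{equation}\label{E:slack}
(m+3,\,c-3)\in\RR_r .
\end{equation}

Let $\mathcal U$ be the tautological quaternionic line bundle on $HP^\infty$, and let $y\in MSp^4(HP^\infty)$ be its Borel class. Let $\xi$ be the M\"obius bundle on $S^1$, and let $\sigma\in MSp^1(S^1)$ be the suspension class. The Borel class of $\xi\otimes_{\mathbb R}\mathcal U$ has the form
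\[
y+\sigma\theta(y),\qquad\theta(y)=\sum_{j\ge1}\theta_jy^j .
\]
The $\theta_j\in MSp_{4j-3}$ are the classes of Ray \cite{Ray}. The first is the topological Hopf map, so $\theta_1^4=0$. The class $\theta_{2j}$ is usually written $\phi_j$.

\begin{thm}[Bakuradze \cite{Ba}]\label{T:Ba}
We have $\phi_j^4=0$ in $MSp_*$ for all $j\ge1$.
\end{thm}

We let $u_i\in M^{2^i-2,1}$, for $i\ge1$, be the permanent cycle determined by $\theta_{2^{i-1}}$.

Now let $k$ be as in Theorem \ref{T:main}. Put $\EE=\MSp[1/e]$ and $k_a=K^M_a(k)/2$. We use the following results.

\smallskip
(A) The mod $2$ motivic cohomology of $k$ is $k_*[\tau]$, with $k_a$ in bidegree $(a,a)$ and $\tau$ in bidegree $(0,1)$ \cite{Vo1}. Pfister forms give isomorphisms $k_a\cong I^a/I^{a+1}$ \cite{OVV}.

(B) A stable operation of bidegree $(i,1)$ in mod $2$ motivic cohomology is zero if $i<0$, and is $0$ or $\tau$ if $i=0$ \cite{Vo2,HKO}.

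(C) The stratification of quaternionic Grassmannians \cite{PW1} gives $\MSp$ a cell presentation with finitely many cells in each bidegree, all of the form $(4i,2i)$ with $i\ge0$ (see also \cite{RSO2}). For such a spectrum the slice completion is the $\eta$-completion once $e$ is inverted \cite[Theorem 3.50]{RSO1}. We write $\widehat\EE$ for this completion of $\EE$.

(D) Suppose $k$ is algebraically closed and $\mathbf F$ is a finite cell spectrum. Then the effective covers satisfy $\pi_{p,q}f_w\mathbf F[1/e]=0$ for $w\gg0$ \cite[Theorem 4]{L1}. In a fixed bidegree the homotopy groups of $\EE$ and $\widehat\EE$ depend only on a finite skeleton. So $\pi_{p,q}\EE=\pi_{p,q}\widehat\EE$ for such $k$.

(E) The isomorphism \eqref{E:BH} holds compatibly with extensions of $k$ \cite[\S8]{BH}. Inverting $e$ does not affect it, because $W$ is $2$-primary torsion in positive characteristic.

\section{The Hopf algebroid of $MSp$ to first order}\label{S:first}

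In this section and the next two everything is localized at $2$. Let $F$ be the universal $2$-typical formal group law over $BP_*=\ZZ_{(2)}[v_1,v_2,\dots]$, with Araki's generators. Put $v_0=2$ and $J=(v_0,v_1,\dots)$. Write $x$ for the coordinate, $\bar x=[-1]_F(x)$ and $Y=-x\bar x$. Then $Y$ is the pullback to $CP^\infty$ of the Borel class of $\mathcal U$ in $BP$. Comparing it with $y$ gives the usual description
\[
N=BP_*MSp=BP_*[q_1,q_2,\dots],\qquad y=Y+\sum_{j\ge1}q_jY^{j+1},
\]
where $q_j$ has weight $2j$.

The ring $M$ is the cohomology of the Hopf algebroid $(N,N\otimes_{BP_*}BP_*BP)$. We denote its right unit by $a\mapsto a'$. Let $g(x)$ be the universal second coordinate. We choose the generators of $BP_*BP=BP_*[t_1,t_2,\dots]$, either the usual ones or their conjugates, so that $g(x)\equiv x+\sum_{i\ge1} t_ix^{2^i}$ modulo $J$. The $q_j'$ are determined by
\begin{equation}\label{E:right}
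Y+\sum q_jY^{j+1}=Y'+\sum q_j'\,Y'^{\,j+1},\qquad Y'=-g(x)g(\bar x).
\end{equation}
Set
\[
A=N/(q_{2^i-1}:i\ge1),\qquad \Gamma=A[t_1,t_2,\dots]/(q'_{2^i-1}:i\ge1).
\]
Thus $(A,\Gamma)$ is the Hopf algebroid induced along $N\to A$. For $j\ne2^i-1$ let $V_j\in A$ be the image of $q_j$. Let $\mm\subset A$ be the ideal generated by $J$ and the $V_j$.

\begin{lem}\label{L:change}
The Hopf algebroid $(A,\Gamma)$ is flat and has cohomology $M$. The ideal $\mm$ is invariant, and $\Gamma/\mm\Gamma$ is the exterior algebra $\Lambda=\Lambda(t_1,t_2,\dots)$ on primitive generators.
\end{lem}

\begin{proof}
Modulo $J$ we have $Y=x^2$ and $Y'=Y+\sum t_i^2Y^{2^i}$. By \eqref{E:right} the images of the $q_j'$ in $(A/J)[t]$ lie in $\FF[V_j,t_i^2]$. Modulo decomposables of that ring, $q'_j$ is $t_i^2$ for $j=2^i-1$ and is $V_j$ otherwise. So the right unit identifies $N/J$ with the subring $\FF[V_j,t_i^2]$ of $\FF[V_j,t_i]$.

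The ideal $J$ is invariant, and it is generated by a sequence which is regular on both $N$ and $A[t]$. By the graded Nakayama lemma $A[t]$ is free over $N$ through the right unit, with basis the square-free monomials in the $t_i$. This gives flatness. The change of rings theorem for a faithfully flat map \cite[Theorem 3.3]{HS} gives the cohomology.

We also get $\Gamma/\mm'\Gamma=\FF[V_j,t_i]/(V_j,t_i^2)=\Lambda$. Hence $\mm\Gamma\subset\mm'\Gamma$, and conjugation gives equality. The $t_i$ are primitive modulo $J$ and squares.
\end{proof}

For $1\le i<j$ write $V_{ij}=V_{ji}$ for the generator of index $2^{i-1}+2^{j-1}-1$. We call the other $V_j$ \emph{free}.

\begin{lem}\label{L:linear}
Modulo $\mm^2\Gamma$ we have
\[
v_i'\equiv v_i+v_0t_i,\qquad V_{ij}'\equiv V_{ij}+v_it_j+v_jt_i+v_0t_it_j,
\]
and $V_j'\equiv V_j$ for the free generators.
\end{lem}

\begin{proof}
Let $\nn=(J,t_1^2,t_2^2,\dots)\subset BP_*BP$. It maps into $\mm\Gamma$, so we may compute modulo $\nn^2$. Signs of elements of $\nn$ are then irrelevant. The first formula follows from $v_n'\equiv\sum_{i=0}^nv_it_{n-i}^{2^i}$ modulo $J^2$ \cite[\S4.3]{Rav}. This is unaffected by the choice of generators, since $t_i$ and its conjugate agree modulo $\nn$.

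Write $\bar x=x+\delta$, where $\delta$ has coefficients in $J$. From $F(x,x+\delta)=0$ we get
\[
\delta\equiv[2]_F(x)\equiv2x+\sum_{i\ge1}v_ix^{2^i}.
\]
Let $T=\sum_{i\ge1}t_ix^{2^i}$. Modulo $\nn$ the series $g$ equals $x+T$ and has derivative $1$. So modulo $\nn^2$ we have $g(\bar x)\equiv g(x)+\delta$ and $g(x)^2\equiv(x+T)^2$. It follows that
\begin{align*}
Y'-Y&\equiv T^2+2xT+T\delta\\
&\equiv\sum_{i\ge1}(t_i^2+v_it_i)x^{2^{i+1}}+\sum_{1\le i<j}(v_it_j+v_jt_i+2t_it_j)x^{2^i+2^j}.
\end{align*}
On the other hand \eqref{E:right} gives $Y'-Y\equiv\sum_j(V_j-V_j')x^{2j+2}$ modulo $\mm^2\Gamma$. Comparing coefficients finishes the proof.
\end{proof}

Filter the normalized cobar complex of $(A,\Gamma)$ by powers of $\mm$. The associated graded is the cobar complex of $\Lambda$ with coefficients in $\gr A=\FF[v_0,v_1,\dots;V_j]$. We compute its cohomology with the Koszul resolution. By Lemma \ref{L:linear} it is the cohomology of the differential algebra
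\[
K=\gr A\otimes\FF[h_1,h_2,\dots],\qquad
dv_i=v_0h_i\ \ (i\ge1),\qquad dV_{ij}=v_ih_j+v_jh_i,
\]
in which the other generators are cycles. This identification is linear over $H^*(\Lambda;\FF)=\FF[h_1,h_2,\dots]$. The bidegrees $(m,s)$ are
\[
|v_i|=(2^i-1,0),\qquad|V_j|=(2j,0),\qquad|h_i|=(2^i-2,1).
\]
We obtain a multiplicative spectral sequence
\begin{equation}\label{E:madic}
H^*(K)\Longrightarrow M^\wedge_2
\end{equation}
with differentials of bidegree $(-1,1)$. It converges strongly. Indeed, in each weight the cobar complex is a bounded complex of finitely generated $\ZZ_{(2)}$-modules, and its $\mm$-adic topology is the $2$-adic one. The completion has no effect for $s>0$.

\begin{lem}\label{L:ray}
The image of $u_i$ in $H^1(\Lambda;\FF)$ is $h_i$.
\end{lem}

\begin{proof}
Let $\pi\colon CP^{2n+1}\to HP^n$ be the projection, with $n$ large. The bundle $\pi^*\mathcal U$ is the quaternionification of a complex line bundle, and $\xi\otimes\mathbb C$ is trivial. Hence $\pi^*\theta(y)=0$.

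Take the $BP$-homology of the function spectra from $HP^n_+$ and $CP^{2n+1}_+$ to $MSp$, and reduce along $N\to A/\mm$. Then $\pi^*$ becomes the inclusion of $\Lambda$-comodules
\[
\FF[y]/(y^{n+1})\subset\FF[x]/(x^{2n+2}),\qquad y=x^2,
\]
with coaction $x\mapsto x+\sum t_iy^{2^{i-1}}$. The class of $\theta(y)$ in $H^1$ of the subcomodule dies in $H^1$ of the larger comodule. So it is in the image of the connecting map, which sends $y^lx$ to $y^l\sum_ih_iy^{2^{i-1}}$. By degree the class is $0$ or $\sum_ih_iy^{2^{i-1}}$. The Hopf map $\theta_1$ reduces to $h_1$, so it is the latter.
\end{proof}

\section{Where one class $h_i$ acts invertibly}\label{S:koszul}

The elements $V_{ij}^2$ are cycles in $K$. Filtering by powers of the ideal they generate, we get $\gr K=\overline K\otimes C$. Here
\[
\overline K=\FF[v_0,v_1,\dots;h_1,h_2,\dots]\otimes\Lambda(V_{ij})
\]
carries the differential above. The factor $C$ is polynomial on the $V_{ij}^2$ and the free $V_j$. It has zero differential and lies in bidegrees $(m,0)$ with $m$ even.

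Fix $r\ge3$. Let $\overline K_r\subset\overline K$ be generated by $v_0$ and the $v_i,h_i,V_{ij}$ with $1\le i,j\le r$, and let $H$ be its cohomology. We give $\overline K_r$ a \emph{multidegree} in $\ZZ^r$ by
\[
\deg v_0=0,\qquad\deg v_i=\deg h_i=\epsilon_i,\qquad\deg V_{ij}=\epsilon_i+\epsilon_j .
\]
The differential preserves it. The same grading on $\overline K$ shows that $\overline K_r$ is a direct summand. Its complement lies in degrees $m\ge2^{r+1}-2$. So $H$ agrees with $H^*(\overline K)$ for $m\le2^{r+1}-3$.

\begin{lem}\label{L:chart}
For $1\le i\le r$ we have
\[
H[h_i^{-1}]=\FF[h_1,\dots,h_r][h_i^{-1}]\otimes\FF[v_i^2]\otimes\Lambda(W_{jl}:j<l,\ j,l\ne i),
\]
where $W_{jl}$ has the degrees of $V_{jl}$. In particular $H[h_i^{-1}]$ is concentrated in even $m$.
\end{lem}

\begin{proof}
For $j,l\ne i$ change variables to
\[
\tilde v_j=v_j+v_ih_j/h_i,\qquad W_{jl}=V_{jl}+(h_jV_{il}+h_lV_{ij})/h_i .
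\]
These are cycles, and $W_{jl}^2=0$. The remaining differentials are $dV_{ij}=h_i\tilde v_j$ and $dv_i=h_iv_0$. Each pair $(V_{ij},\tilde v_j)$ contributes only constants to the cohomology. The pair $(v_i,v_0)$ contributes $\FF[v_i^2]$.
\end{proof}

\begin{lem}\label{L:key}
Let $\mu\in\ZZ^r$ have $\mu_i\ge r-2$, and let $s\ge1$. Then $h_i\colon H^s_\mu\to H^{s+1}_{\mu+\epsilon_i}$ is an isomorphism. Hence $H^s_\mu=H[h_i^{-1}]^s_\mu$.
\end{lem}

\begin{proof}
Put $\nu=\mu+\epsilon_i$. It is enough to show that $\overline K_r/(h_i)$ has no cohomology with $s>0$ in multidegree $\nu$. Let $K'$ be the subalgebra on the generators not involving the index $i$. Then
\[
\overline K_r/(h_i)=K'\otimes\FF[v_i]\otimes\Lambda(V_{ij}:j\ne i),\qquad dv_i=0,\qquad dV_{ij}=v_ih_j .
\]
Consider the part whose multidegree has $i$th coordinate $\nu_i$. It is free over $K'$ on the elements $v_i^{\nu_i-|S|}\prod_{j\in S}V_{ij}$. Since $\nu_i\ge r-1$, every subset $S$ of $\{1,\dots,r\}\smallsetminus\{i\}$ occurs. So this part is the full Koszul complex of $K'$ on the regular sequence of cycles $(h_j)_{j\ne i}$. It is quasi-isomorphic to $K'/(h_j:j\ne i)$, which lies in $s=0$.
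\end{proof}

A nonzero element of multidegree $\mu$ and degree $s$ has $\sum\mu_i\ge s$. This holds in $\overline K_r$ and in its localizations at products of the $h_j$. So for such an element
\begin{equation}\label{E:pigeon}
\begin{aligned}
s>r(r-3)&\ \Longrightarrow\ \mu_i\ge r-2\text{ for some }i,\\
s>r(r+1)&\ \Longrightarrow\ \mu_i\ge r+2\text{ for some }i.
\end{aligned}
\end{equation}

\begin{lem}\label{L:collapse}
For $m\le2^{r+1}-3$ and $s\ge r(r-3)+2$, the group $M^{m,s}$ has a finite filtration with associated graded $(H\otimes C)^{m,s}$. Between such groups, multiplication by $u_i$ preserves the filtrations and induces multiplication by $h_i$.
\end{lem}

\begin{proof}
By \eqref{E:pigeon} and the last two lemmas, $H\otimes C$ vanishes for $m$ odd and $s>r(r-3)$. The differentials of $H^*(\overline K)\otimes C\Rightarrow H^*(K)$ and of \eqref{E:madic} have bidegree $(-1,1)$. So in neither spectral sequence can a nonzero differential enter or leave the stated range. Refine the filtration given by the second spectral sequence by that given by the first. The last assertion follows from Lemma \ref{L:ray}.
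\end{proof}

The elements $u_i^4$ are central in $M$. Write $M_j=M/(u_1^4,\dots,u_j^4)$, so that $M_0=M$.

\begin{prop}\label{P:E2}
Let $(m,s)\in\RR_r$.
\begin{enumerate}
\item The group $M^{m,s}$ vanishes for $m$ odd. It is killed by $2$, and $u_1\colon M^{m,s}\to M^{m,s+1}$ is injective.
\item We have $M_r^{m,s}=0$. For $0\le j<r$, the multiplication $u_{j+1}^4\colon M_j\to M_j$ is injective in the degree where its target is $M_j^{m,s}$.
\item For $m=2d$, the dimension of $M^{m,s}$ is the coefficient of $X^d$ in
\[
\prod_{j\ne2^i-1}\frac1{1-X^j}\;\sum_{n\ge0}\frac{X^{s(2^n-1)}}{D_n(X)} .
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) The vanishing and the injectivity hold on the associated graded by \eqref{E:pigeon} and Lemmas \ref{L:chart} and \ref{L:key}. Since $2u_1=0$, the injectivity gives $2M^{m,s}=0$.

(2) Consider the Koszul complex of $M$ on $u_1^4,\dots,u_j^4$ in total bidegree $(m,s)$. It suffices to show that its $H_1$ vanishes for every $j\le r$ and that its $H_0$ vanishes for $j=r$. Only the terms in filtrations $s$, $s-4$ and $s-8$ are involved. We have $s-8\ge r(r-3)+2$, so Lemma \ref{L:collapse} reduces us to the same statement for $H$ and $h_1^4,\dots,h_j^4$.

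Fix a total multidegree $\mu$. By \eqref{E:pigeon} we may assume that some $\mu_i$ is at least $r+2$. Every term of the Koszul complex then has $i$th coordinate at least $r-2$. By Lemma \ref{L:key} we may replace $H$ by $H[h_i^{-1}]$. This module is free over $\FF[h_1,\dots,h_r][h_i^{-1}]$, and the statement follows.

(3) Consider the augmented \v Cech complex
\[
H\to\bigoplus_jH[h_j^{-1}]\to\bigoplus_{j<l}H[h_j^{-1},h_l^{-1}]\to\cdots
\]
in degrees $(\mu,s)$. By \eqref{E:pigeon} and Lemma \ref{L:key} it is unchanged on inverting some $h_i$. So it is exact. Let $\mathcal H$ be the sheaf on $\mathbb P^{r-1}=\operatorname{Proj}\FF[h_1,\dots,h_r]$ associated to $H$. We have shown that $H^s$ is the space of sections of $\mathcal H(s)$ and that $\mathcal H(s)$ has no higher cohomology.

The differential also preserves the polynomial degree in the generators other than the $h_j$. With Lemma \ref{L:chart}, this makes $\mathcal H$ a direct sum of vector bundles, equivariant for the diagonal torus. That lemma gives the fibers at the $r$ fixed points. By the localization formula in equivariant $K$-theory, the multigraded character of $H^s$ is
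\[
\sum_{i=1}^r\frac{z_i^s}{\prod_{j\ne i}(1-z_j/z_i)}\cdot\frac{\prod_{j<l;\ j,l\ne i}(1+z_jz_l)}{1-z_i^2}.
\]
Since $m$ is the weight minus $s$, we get the series in $X^{m/2}$ by setting $z_i=X^{(2^i-1)/2}$ and dividing by $X^{s/2}$. After this substitution, the product of $\prod_{j<l}(1+z_jz_l)$ with the series of $C$ is congruent to $\prod_{j\ne2^i-1}(1-X^j)^{-1}$ modulo $X^{2^r-1}$. Putting $i=n+1$ gives the stated series, except that the indices in the sum and in $D_n$ are restricted to be less than $r$. The omitted terms and factors do not change the series modulo $X^{2^r-1}$, and $d\le2^r-2$.
\end{proof}

\section{The differential $d_3$}

\begin{thm}\label{T:exact}
Let $(m,s)\in\RR_r$. Then $(M,d_3)$ is exact at $M^{m,s}$. If $m=2d$, then $Z^{m,s}$ has dimension $z(d,s)$.
\end{thm}

\begin{proof}
By Theorem \ref{T:Ba} the permanent cycle $u_i^4$ is zero at $E_\infty$. It has filtration $4$, and nonzero differentials have odd length. So $u_i^4=d_3x_i$ for some $x_i$.

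Each $M_j$ is a differential algebra. We show by descending induction on $j\le r$ that every cycle $a\in M_j^{m,s}$ is a boundary. For $j=r$ the group is zero. For $j<r$ the inductive hypothesis lets us write $a=d_3b+u_{j+1}^4a_1$ in $M_j$. Then $u_{j+1}^4d_3a_1=0$ in $M_j^{m-2,s+3}$. Proposition \ref{P:E2}(2) gives $d_3a_1=0$. Hence $a=d_3(b+x_{j+1}a_1)$.

For $m=2d$ we now have a finite exact sequence
\[
0\to Z^{2d,s}\to M^{2d,s}\to M^{2d-2,s+3}\to M^{2d-4,s+6}\to\cdots
\]
within $\RR_r$. Taking the alternating sum of dimensions multiplies the $n$th term in Proposition \ref{P:E2}(3) by $\sum_{l\ge0}(-X^{1+3(2^n-1)})^l$. The result is \eqref{E:z}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:top}]
Part (1) follows from Theorem \ref{T:exact} and \eqref{E:slack}, since $n=2m+s\ge2m$.

For (2) we use $BP$-synthetic spectra \cite{Ps}, writing $\lambda$ for their deformation parameter. The synthetic analogue $R$ of $MSp$ is a $\lambda$-complete commutative algebra. Inverting $\lambda$ gives $MSp$. Reduction modulo $\lambda$ is symmetric monoidal and gives the comodule $N$. An element of $MSp_n$ of filtration at least $s$ lifts to the homotopy of $R$ in dimension $n$ and filtration $s$ \cite[\S9 and Appendix A]{BHS}. In particular $\theta_{2^{i-1}}$ has a lift $\tilde u_i$ in filtration $1$, which reduces to $u_i$.

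For this proof let $r=\lfloor\log_2n\rfloor$, and form the $R$-modules
\[
Q=\bigotimes_{i=1}^rR/\tilde u_i,\qquad Q'=\bigotimes_{i=1}^rR/\tilde u_i^4 .
\]
Then $Q/\lambda$ is the tensor product of the rank $2$ extensions of comodules classified by the $u_i$. By Lemma \ref{L:ray} its reduction along $N\to A/\mm$ is $\Lambda(t_1,\dots,t_r)$. So its $\mm$-adic spectral sequence starts from
\[
H^*\bigl(\Lambda;\gr A\otimes\Lambda(t_1,\dots,t_r)\bigr)=H^*\bigl(\Lambda(t_i:i>r);\gr A\bigr).
\]
This vanishes for $s>0$ and $m\le2^{r+1}-3$.

The module $Q'$ is an iterated extension of copies of $Q$, shifted by the degrees of the monomials $\prod\tilde u_i^{a_i}$ with $0\le a_i\le3$. So the homotopy of $Q'/\lambda$ vanishes in filtrations above $3r$, in dimensions $n$ and $n+1$. Since $Q'$ is $\lambda$-complete, its own homotopy vanishes in dimension $n$ and filtrations above $3r$. But the unit $MSp\to Q'[\lambda^{-1}]$ is split injective by Theorem \ref{T:Ba}. This proves the first assertion of (2). The second follows because torsion classes have positive filtration.
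\end{proof}

\section{The slices of $\MSp$}

We write $\HH B$ for the motivic Eilenberg--Mac\,Lane spectrum of an abelian group $B$.

\begin{lem}\label{L:slices}
There are equivalences, natural in $k$,
\[
s_w\EE\simeq\bigvee_{s\ge0}\Sigma^{2w-s,w}\,\HH\bigl(M^{w-s,s}[1/e]\bigr).
\]
The map $\eta$ induces multiplication by $u_1$ on the coefficient groups. For $(m,s)\in\RR_r$ and $w=m+s$, the component of the first slice differential $s_w\EE\to\Sigma^{1,0}s_{w+1}\EE$ from the summand $M^{m,s}$ to the summand $M^{m-2,s+3}$ is $\tau\otimes d_3$.
\end{lem}

\begin{proof}
We follow the computation for the sphere in \cite[\S2.2]{RSO1}. The spectrum $\EE$ is effective, and the fiber of the unit of $\MGL$ is $1$-effective. Hence
\[
s_w\EE=\Tot s_w(\MGL^{\wedge\bullet+1}\wedge\EE).
\]
The module $\MGL\wedge\MSp$ is free on the monomials in the $q_j$. The cosimplicial structure is given by the same formulas as in topology, because it is determined by the comparison of Borel classes. By the known slices of $\MGL$, the right side is the tensor product of $\Sigma^{2w,w}\HH\ZZ[1/e]$ with the weight $w$ cobar complex of $MU_*MSp$. We split this complex of abelian groups into its cohomology groups, once for all fields. The same description applies to $\EE/\eta$, and the connecting map is multiplication by $u_1$.

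The component in question has bidegree $(0,1)$. By (B) it is $\tau\otimes\partial$ for a linear map $\partial$. After localization at $2$ the description above is valid over $\ZZ[1/2]$ \cite[\S2.1]{RSO1}. The slice tower over $\ZZ[1/2]$ pulls back to the one over $k$, since pullback preserves effectivity and these particular slices. The class $\tau$ generates $H^{0,1}(\ZZ[1/2];\FF)$. So $\partial$ does not depend on $k$, and we may take $k=\mathbb C$.

Now we use Levine's comparison \cite{L2}. Betti realization sends $f_w(\MGL^{\wedge n}\wedge\MSp)$ to the Postnikov cover $(MU^{\wedge n}\wedge MSp)_{\ge2w}$ for $n\ge1$. Hence it maps the slice tower of $\MSp$ to the tower
\[
w\mapsto\Tot\,(MU^{\wedge\bullet+1}\wedge MSp)_{\ge2w},
\]
and this map is an equivalence on layers. By d\'ecalage the first differential of the last tower is the Adams--Novikov $d_3$. Since $\tau$ realizes to $1$, we get $\partial=d_3$.
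\end{proof}

Put $\widehat G^{m,c}=\pi_{2m+c,\,m+c}\widehat\EE$. Multiplication by $\eta$ raises $c$ by one. Multiplication by Morel's class $[u]\in\pi_{-1,-1}$ of a unit $u\in k^\times$ lowers $c$ by one \cite{Mo}.

\begin{prop}\label{P:complete}
Suppose $(m+2,c-2)\in\RR_r$. If $m$ is odd, then $\widehat G^{m,c}=0$. If $m$ is even, then $\widehat G^{m,c}$ has a complete separated filtration $F^0\supset F^1\supset\cdots$, natural in $k$, with
\[
\gr^a\widehat G^{m,c}=k_a\otimes Z^{m,c+a}.
\]
Between such groups, $\eta$ preserves $F^a$ and induces $1\otimes u_1$. The class $[u]$ sends $F^a$ to $F^{a+1}$ and induces multiplication by $\{u\}\in k_1$.
\end{prop}

\begin{proof}
We use the slice spectral sequence in weight $q=m+c$. Its differentials change $(m,c)$ by $(-1,1)$.

First let $(m,c)$ be any point of $\RR_r$. The slice of index $q+b$ contributes the groups
\[
H^{a,b}\bigl(k;M^{m-j,\,c+b+j}[1/e]\bigr),\qquad j=b-a .
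\]
These vanish unless $b\ge0$ and $j\ge0$. So only coefficient groups in $\RR_r$ occur, and these are $\FF$-vector spaces. By (A) the first page is
\[
E_1^{m,c}=\bigoplus_{a,j\ge0}\tau^jk_a\otimes M^{m-j,\,c+a+2j}.
\]
The component of the first differential from filtration $s$ to filtration $s'$ of $M$ has bidegree $(s+3-s',1)$. It vanishes for $s'>s+3$ by (B). It is $\tau\otimes d_3$ for $s'=s+3$. For $s'<s+3$ it raises $a$.

So filter $E_1$ by $a$. This filtration is finite on each slice, and the associated graded differential is $\tau\otimes d_3$. If $(m+1,c-1)\in\RR_r$, then Theorem \ref{T:exact} shows that its homology at $(m,c)$ has no terms with $j>0$. That homology is therefore
\begin{equation}\label{E:E2}
\bigoplus_{a\ge0}k_a\otimes Z^{m,c+a},
\end{equation}
which vanishes for $m$ odd.

Under the hypothesis of the proposition this computation applies at $(m+1,c-1)$, at $(m,c)$ and at $(m-1,c+1)$. By parity, $E_2^{m,c}=E_\infty^{m,c}$ is given by \eqref{E:E2}. Also by parity, no differential after the first leaves $(m,c)$ or $(m+1,c-1)$. The complete convergence lemma \cite[IX.5.4]{BK} and (C) identify \eqref{E:E2} with the associated graded of a complete separated filtration on $\widehat G^{m,c}$. The $a$th summand has slice index $q+a$.

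The class $[u]$ acts on the slices through their $\HH\ZZ$-module structure. The class $\eta$ lifts to maps $\Sigma^{1,1}f_w\EE\to f_{w+1}\EE$. By Lemma \ref{L:slices} it acts on slices by $u_1$, together with possible Bockstein components. These change $m$ by one in the coefficient group, so they vanish here.
\end{proof}

\section{Removing the completion}

Let $\widehat W=\varprojlim W/I^a$, and let $\widehat I^{\,a}$ be the kernel of $\widehat W\to W/I^a$. For $m=2d$ put
\[
G=\pi_{m,0}\,\EE[\eta^{-1}],\qquad\widehat G=\pi_{m,0}\,\widehat\EE[\eta^{-1}]=\varinjlim_c\widehat G^{m,c}.
\]
By \eqref{E:BH} the module $G$ is free of rank $P(d)$ over $W$.

\begin{lem}\label{L:basis}
Suppose $m=2d$ and $(m+2,c_0-2)\in\RR_r$. There are a $W$-basis $(g_\alpha)$ of $G$, defined over the prime field, and integers $c_\alpha\ge c_0$ with the following properties.
\begin{enumerate}
\item For $s\ge c_0$, exactly $z(d,s)$ of the $c_\alpha$ are at most $s$.
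\item The $g_\alpha$ form a $\widehat W$-basis of $\widehat G$.
\item For $c\ge c_0$, the map $\widehat G^{m,c}\to\widehat G$ is injective with image $\bigoplus_\alpha\widehat I^{\,c_\alpha-c}g_\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{P:E2} and Theorem \ref{T:exact}, multiplication by $u_1$ makes the $Z^{m,s}$ with $s\ge c_0$ an increasing chain of vector spaces of dimensions $z(d,s)$. The chain is eventually constant. Let $Z$ be its union. Choose a basis $(\bar g_\alpha)$ of $Z$ and integers $c_\alpha\ge c_0$ such that the $\bar g_\alpha$ with $c_\alpha\le s$ form a basis of $Z^{m,s}$. This gives (1).

By Proposition \ref{P:complete} the maps $\eta\colon\widehat G^{m,c}\to\widehat G^{m,c+1}$ are injective for $c\ge c_0$ and bijective for $c\gg0$. We regard their sources as subgroups of $\widehat G$. Let $\hat g_\alpha\in\widehat G^{m,c_\alpha}$ be any lifts of the classes $\bar g_\alpha\in\gr^0\widehat G^{m,c_\alpha}$.

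The ideal $I^a$ is additively generated by the Pfister forms $\pm\eta^a[u_1']\cdots[u_a']$ with $u_i'\in k^\times$, for $a\ge1$. So for $a\ge\max(0,c_\alpha-c)$ we have $I^a\hat g_\alpha\subset F^a\widehat G^{m,c}$. By (A) the induced map on $\gr^a$ sends $I^a/I^{a+1}$ isomorphically onto $k_a\otimes\bar g_\alpha$. The $\bar g_\alpha$ with $c_\alpha-c\le a$ form a basis of $Z^{m,c+a}$. Hence the map
\[
\bigoplus_\alpha I^{c_\alpha-c}\hat g_\alpha\to\widehat G^{m,c}
\]
is an isomorphism on associated gradeds, and so it becomes an isomorphism after completion. Thus (2) and (3) hold for \emph{any} choice of lifts. It remains to choose the lifts to be a basis of $G$.

By (E) and naturality, the map $G/IG\to\gr^0\widehat G=Z$ is unchanged when $k$ is replaced by its algebraic closure. There it is an isomorphism by (D). So $G\otimes_W\widehat W\cong\widehat G$ over every $k$.

Now work over the prime field. Choose $l\ge1$ with $\widehat I^{\,l}\widehat G\subset\widehat G^{m,c_0}$. The $\hat g_\alpha$ give a basis of $G/I^lG$ over the local ring $W/I^l$. Multiply one of them by a unit of $\widehat W$, so that this basis differs from the reduction of a basis of $G$ by a matrix of determinant $1$. Such a matrix is a product of elementary matrices, so it lifts to an invertible matrix over $W$. We obtain a basis $(g_\alpha)$ of $G$ with $g_\alpha\equiv\hat g_\alpha$ modulo $\widehat I^{\,l}\widehat G$. Then $g_\alpha$ lies in $\widehat G^{m,c_\alpha}$ and lifts $\bar g_\alpha$. These properties persist under extension to $k$.
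\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $c_1$ be the least integer $c$ satisfying the hypothesis. By \eqref{E:slack}, Proposition \ref{P:complete} applies to every $(m',c')$ with $m'\le m+1$ and $c'\ge c_1-1$. The arithmetic square for $\eta$ gives an exact sequence
\begin{multline*}
\widehat G^{m+1,c-1}\oplus\pi_{p+1,q}\EE[\eta^{-1}]\to\pi_{p+1,q}\widehat\EE[\eta^{-1}]\to\pi_{p,q}\EE\\
\to\widehat G^{m,c}\oplus\pi_{p,q}\EE[\eta^{-1}]\to\pi_{p,q}\widehat\EE[\eta^{-1}].
\end{multline*}

Suppose $m$ is odd. The fourth term vanishes by Proposition \ref{P:complete} and \eqref{E:BH}. Apply Lemma \ref{L:basis} to the stem $m+1$ with $c_0=c_1-1$. Since $W+\widehat I^{\,a}=\widehat W$ for all $a$, the first map is surjective. Hence $\pi_{p,q}\EE=0$.

Suppose $m=2d$. The second term vanishes by Proposition \ref{P:complete}. Apply Lemma \ref{L:basis} with $c_0=c_1$. It identifies $\pi_{p,q}\EE$ with the inverse image of $\widehat G^{m,c}$ in $G$, which is
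\[
\bigoplus_\alpha I^{c_\alpha-c}g_\alpha .
\]
Part (1) of the lemma gives the multiplicities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Let $a$ be a homogeneous element. The stem $m$ of $ab^l$ grows at most linearly in $l$, while its degree $c$ grows linearly with positive slope. So for $l\gg0$ either $ab^l$ lies in a negative stem and is zero, or Theorem \ref{T:main} applies to it. If $a$ lies in an odd stem, then $ab^l=0$ for large even $l$. If $a$ is killed by a power of $\eta b$, then $ab^l=0$ for large $l$. This proves the first assertion. Taking $a=1$ gives the second.
\end{proof}

\begin{thebibliography}{RSO2}

\bibitem[AV]{AV} A.~L. Anisimov and V.~V. Vershinin, \emph{Symplectic cobordism in small dimensions and a series of elements of order four}, arXiv:1202.4954.

\bibitem[Ba]{Ba} M.~Bakuradze, \emph{The transfer and symplectic cobordism}, Trans. Amer. Math. Soc. 349 (1997), 4385--4399.

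\bibitem[BH]{BH} T.~Bachmann and M.~J. Hopkins, \emph{$\eta$-periodic motivic stable homotopy theory over fields}, arXiv:2005.06778.

\bibitem[BHS]{BHS} R.~Burklund, J.~Hahn and A.~Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023).

\bibitem[BK]{BK} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[Bo]{Bo} B.~I. Botvinnik, \emph{Manifolds with singularities and the Adams--Novikov spectral sequence}, London Math. Soc. Lecture Note Ser. 170, 1992.

\bibitem[Gh]{Gh} B.~Gheorghe, \emph{Exotic motivic periodicities}, arXiv preprint, 2017.

\bibitem[Gi]{Gi} P.~Gigli, \emph{Generators of the algebraic symplectic bordism ring}, arXiv:2502.01404.

\bibitem[HKO]{HKO} M.~Hoyois, S.~Kelly and P.~A. {\O}stv{\ae}r, \emph{The motivic Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. 19 (2017).

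\bibitem[HS]{HS} M.~Hovey and H.~Sadofsky, \emph{Invertible spectra in the $E(n)$-local stable homotopy category}, J. London Math. Soc. 60 (1999).

\bibitem[Ko]{Ko} S.~O. Kochman, \emph{The symplectic cobordism ring I, II}, Mem. Amer. Math. Soc. no.~228 (1980) and no.~271 (1982).

\bibitem[L1]{L1} M.~Levine, \emph{Convergence of Voevodsky's slice tower}, Doc. Math. 18 (2013).

\bibitem[L2]{L2} M.~Levine, \emph{The Adams--Novikov spectral sequence and Voevodsky's slice tower}, Geom. Topol. 19 (2015).

\bibitem[Mo]{Mo} F.~Morel, \emph{$\mathbb A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[NRZ]{NRZ} A.~Nandy, O.~R\"ondigs and E.~Zolotarev, \emph{Slices of the special linear algebraic cobordism spectrum}, arXiv:2606.05020.

\bibitem[OVV]{OVV} D.~Orlov, A.~Vishik and V.~Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. 165 (2007).

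\bibitem[Ps]{Ps} P.~Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).

\bibitem[PW1]{PW1} I.~Panin and C.~Walter, \emph{Quaternionic Grassmannians and Borel classes in algebraic geometry}, arXiv preprint, 2010.

\bibitem[PW2]{PW2} I.~Panin and C.~Walter, \emph{On the algebraic cobordism spectra MSL and MSp}, arXiv:1011.0651.

\bibitem[PW3]{PW3} I.~Panin and C.~Walter, \emph{On the relation of symplectic algebraic cobordism to hermitian $K$-theory}, arXiv preprint, 2010.

\bibitem[Rav]{Rav} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[Ray]{Ray} N.~Ray, \emph{Indecomposables in $\mathrm{Tors}\,MSp_*$}, Topology 10 (1971).

\bibitem[RO]{RO} O.~R\"ondigs and P.~A. {\O}stv{\ae}r, \emph{Slices of hermitian $K$-theory and Milnor's conjecture on quadratic forms}, Geom. Topol. 20 (2016).

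\bibitem[RSO1]{RSO1} O.~R\"ondigs, M.~Spitzweck and P.~A. {\O}stv{\ae}r, \emph{The first stable homotopy groups of motivic spheres}, Ann. of Math. 189 (2019).

\bibitem[RSO2]{RSO2} O.~R\"ondigs, M.~Spitzweck and P.~A. {\O}stv{\ae}r, \emph{Cellularity of hermitian $K$-theory and Witt-theory}, arXiv preprint, 2016.

\bibitem[Ve1]{Ve1} V.~V. Vershinin, \emph{S.~P. Novikov's algebraic spectral sequence for the spectrum $MSp$}, Siberian Math. J. 21 (1980), 19--31.

\bibitem[Ve2]{Ve2} V.~V. Vershinin, \emph{Symplectic cobordism with singularities}, Math. USSR-Izv. 22 (1984), 211--226.

\bibitem[Vo1]{Vo1} V.~Voevodsky, \emph{Motivic cohomology with $\ZZ/2$-coefficients}, Publ. Math. IH\'ES 98 (2003).

\bibitem[Vo2]{Vo2} V.~Voevodsky, \emph{Motivic Eilenberg--MacLane spaces}, Publ. Math. IH\'ES 112 (2010).

\end{thebibliography}

\end{document}
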